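\documentclass[a4paper]{amsart}
\title[Isometric embeddings with finitely many creases]{%
  Isometric embeddings of closed surfaces\\
  in $\R^3$ with finitely many creases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{maintheorem}{Theorem}
 \renewcommand{\themaintheorem}{\Alph{maintheorem}}
 \newtheorem{proposition}[theorem]{Proposition}
 \newtheorem{fact}[theorem]{Fact}
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
 \newtheorem{definition}[theorem]{Definition}
 \newtheorem{remark}[theorem]{Remark}
 \newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\pt}[1]{\mathsf{#1}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\begin{document}
\begin{abstract}
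Let $M^2$ be a closed oriented $2$-manifold with a $C^\infty$ Riemannian
metric whose Gaussian curvature has $0$ as a regular value.
This condition is open and dense, and it holds for every hyperbolic metric.
We show that $M^2$ has an isometric embedding into $\R^3$ made of finitely
many smooth pieces joined along curved creases, and that such embeddings
approximate every short embedding.
This is a Riemannian counterpart of the Burago-Zalgaller theorem on
polyhedra.
The proof uses an intrinsic formulation of creases, in which the
Gauss-Codazzi equations become globally solvable.
\end{abstract}
\maketitle

\section*{Introduction}
Let $(M^2,g)$ be a closed oriented Riemannian $2$-manifold of class
$C^\infty$, and $K$ its Gaussian curvature.
By a {\em graph\/} in $M^2$ we mean a finite union of regular $C^2$-arcs
(the {\em edges}), which are $C^\infty$ away from their end points
(the {\em vertices}) and meet only at vertices.
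The components of its complement are the {\em faces}.
A continuous map $f\colon M^2\to\R^3$ is called
{\em piecewise smooth isometric\/} if, for some graph, its restriction to
each face is an isometric immersion which is $C^\infty$ up to the open
edges and $C^2$ up to the vertices.
Such a map preserves the lengths of curves.
We call it an {\em embedding\/} if it is injective.
If the two unit normals at each point of an edge are joined by an arc, then
$f$ becomes, away from the vertices, the projection of a piecewise smooth
Legendrian surface.
In this sense $f$ is a wave front with corank one singular points over its
creases.

The intrinsic theory of fronts of Saji, Umehara and Yamada \cite{SUY}
raises the question of which intrinsic geometries occur in $\R^3$ when
singular points are allowed.
The known realization theorems for fronts with a prescribed metric
(Kossowski \cite{Ko}, Honda-Naokawa-Umehara-Yamada \cite{HNUY})
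are local and real analytic.
Globally, the question is difficult even for Riemannian metrics.
A smooth isometric embedding exists if $K>0$ (Weyl's problem, see
\cite{Ni}), but not even a $C^2$ isometric immersion exists if $K\le0$.
There are two classical general existence theorems in $\R^3$.
Nash \cite{Na} and Kuiper \cite{Ku} give isometric embeddings of class
$C^1$ (see \cite{CDS} for H\"older refinements), but the limit process
provides no smooth pieces.
Burago and Zalgaller \cite{BZ} give embeddings with finitely many planar
pieces, but only for polyhedral metrics.
The closest result we know for curved metrics is the construction of
piecewise smooth immersions of large hyperbolic discs in \cite{SV}.
In $\R^4$, smooth isometric immersions of all closed surfaces were recently
announced in \cite{O1}.

In this paper we prove that {\em if $0$ is a regular value of $K$, then
$(M^2,g)$ has a piecewise smooth isometric embedding into $\R^3$}.
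Moreover, such embeddings approximate every short embedding
(Theorem~\ref{thm:B} in Section~\ref{sec:intrinsic}).
As in \cite{SUY}, we first forget the ambient space.
We define creases intrinsically, and solve the Gauss-Codazzi equations on
all of $M^2$ with finitely many creases (Theorem~\ref{thm:A}).
The main new ingredient is the gluing theorem of Section~\ref{sec:glue}.
The resulting abstract surface is then folded into $\R^3$, by adapting to
curved faces the pleating construction of Zalgaller \cite{Z} and
Burago-Zalgaller \cite{BZ}.

We do not treat metrics with degenerate zeros of $K$.
At such a zero even a local smooth immersion may fail to exist, according
to \cite{O2}.

\section{An intrinsic approach to creased surfaces}
\label{sec:intrinsic}

In this section we define creases without reference to $\R^3$, and state
the main theorems.
A {\em congruence\/} of $\R^3$ is allowed to reverse the orientation.

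\begin{definition}
 A nowhere vanishing symmetric $2$-tensor $h$ of class $C^\infty$ on a
 domain of $M^2$ is called a {\em shape form\/} if
 \begin{equation}\label{eq:GC}
   \det h=K\det g,\qquad (\nabla_Xh)(Y,Z)=(\nabla_Yh)(X,Z).
 \end{equation}
\end{definition}

On a simply connected domain, $\pm h$ is the second fundamental form of an
isometric immersion, which is unique up to a unique congruence.
We say that this immersion {\em realizes\/} $h$.

\begin{remark}
 Write $h=g(\psi\,\cdot,\cdot)$.
 The second equation in \eqref{eq:GC} says that $(TM^2,g,\nabla,\psi)$ is
 a coherent tangent bundle in the sense of \cite{SUY}.
 Its singular set is $\{K=0\}$, and $0$ is a regular value of $K$ exactly
 when all its singular points are non-degenerate.
 If $K<0$ and $h$ is defined on all of $M^2$, the signed Gauss-Bonnet
 formula of \cite[Theorem B]{SUY} reads $\chi(M^2)=-\chi(M^2)$, which is
 false.
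 So creases are needed already at the intrinsic level.
\end{remark}

\begin{fact}[Darboux, see \cite{HH}]\label{fact:darboux}
 If $|dz|<1$ and $2\rho>|d\rho|^2$, then each of the tensors
 \[
   \frac{\nabla^2z}{\sqrt{1-|dz|^2}},\qquad
   \frac{g-\nabla^2\rho}{\sqrt{2\rho-|d\rho|^2}}
 \]
 satisfies the second equation in \eqref{eq:GC} whenever it satisfies the
 first.
\end{fact}

\begin{definition}[Creases]\label{def:crease}
 Let $\gamma$ be an arc parametrized by arclength, with unit tangent $T$,
 unit normal $N$ and geodesic curvature $\kappa_g$.
 Let $h_1$, $h_2$ be shape forms on its two sides, smooth up to $\gamma$.
 We call $\gamma$ a {\em crease\/} between $h_1$ and $h_2$ if, for a
 suitable choice of their signs, there is a function $\phi$ with values in
 $(0,\pi/2)$ such that
 \begin{gather}
   h_1(T,T)=h_2(T,T)=:k\ne0,\label{eq:crease1}\\
   \kappa_g=k\cot\phi,\qquad 2\phi'=-h_1(T,N)-h_2(T,N).\label{eq:crease2}
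 \end{gather}
 The function $\phi$ is called the {\em half angle\/} of the crease.
\end{definition}

The next computation is classical; compare \cite{FT} for folded paper and
\cite{HNUY} for cuspidal edges.

\begin{lemma}\label{lem:crease}
 Let $\gamma$ be a crease, and let $f_1$ realize $h_1$.
 Then there is a realization $f_2$ of $h_2$ such that $f_1=f_2$ on
 $\gamma$ and the angle between $df_1(N)$ and $df_2(N)$ is $2\phi$.
 The space curve $f_1\circ\gamma$ has non-zero curvature, and its
 osculating plane makes the angle $\phi$ with both tangent planes.
\end{lemma}
\begin{proof}
 Take any realization $f_2$.
 Let $\nu_j$ be the unit normal of $f_j$ corresponding to $h_j$, and set
 \[
  T_j=df_j(T),\quad
  P_j=\cos\phi\,df_j(N)+\sin\phi\,\nu_j,\quad
  B_j=-\sin\phi\,df_j(N)+\cos\phi\,\nu_j.
 \]
 Then $T_j'=(k/\sin\phi)P_j$ and $P_j'\cdot B_j=\phi'+h_j(T,N)$.
 By \eqref{eq:crease2}, the frames $(T_1,P_1,B_1)$ and $(T_2,P_2,-B_2)$
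 satisfy the same Frenet equations.
 So one congruence carries the second framed curve onto the first, and we
 compose $f_2$ with it.
\end{proof}

\begin{example}
 Cut a surface obliquely by a plane along a curve with $k\ne0$, and reflect
 one of the two parts in that plane.
 This gives a crease with $h_1=h_2$.
 Such creases change the immersion but not the shape form.
\end{example}

\begin{definition}
 A {\em creased structure\/} on $(M^2,g)$ consists of a graph $\Gamma$,
 whose edges meet at positive angles, and a shape form on each face.
 We require that the forms be smooth up to the open edges and continuous
 up to the vertices, and that each edge be a crease, with
 \eqref{eq:crease1} and \eqref{eq:crease2} valid up to its end points.
\end{definition}

Let $U$ be a simply connected domain containing no vertex.
By continuing a local realization across the edges as in the proof of
Lemma~\ref{lem:crease}, we get a continuous map $U\to\R^3$, unique up to a
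unique congruence.
We call it a {\em developing map}.
No condition is imposed on the monodromy around the vertices or along other
loops.

\begin{maintheorem}\label{thm:A}
 Suppose that $0$ is a regular value of $K$.
 Then there is an integer $m$ with the following property.
 For every $\eta>0$, there is a creased structure on $(M^2,g)$ whose half
 angles are less than $\eta$ and which has at most $m$ edges at each
 vertex.
\end{maintheorem}

A $C^1$-embedding $f_0\colon M^2\to\R^3$ is called {\em short\/} if
$df_0\cdot df_0\le g$.
Every embedding becomes short after a homothety.

\begin{maintheorem}\label{thm:B}
 Let $(M^2,g)$ be a closed oriented Riemannian $2$-manifold such that $0$
 is a regular value of $K$.
 Then every short embedding $M^2\to\R^3$ is a uniform limit of piecewise
 smooth isometric embeddings.
 Their pieces are $C^\infty$ up to the boundary, except possibly at
 vertices where $K>0$.
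\end{maintheorem}

By Thom's transversality theorem, the hypothesis holds for an open dense
set of metrics in the $C^\infty$-topology.
It holds trivially if $K$ has no zeros.

\begin{corollary}
 Every closed oriented surface of negative curvature can be isometrically
 embedded in $\R^3$ as a union of finitely many $C^\infty$ pieces.
\end{corollary}

The proofs of Theorems~\ref{thm:A} and \ref{thm:B} are given in
Sections~\ref{sec:A} and \ref{sec:B}.

\section{Shape forms near points and near singular curves}

Here we construct the pieces which will be glued together.

\begin{proposition}\label{prop:point}
 Let $K(p)\ne0$, and let $h_0$ be a symmetric form on $T_pM^2$ with
 $\det h_0=K\det g$.
 Then there are germs of shape forms at $p$ whose values at $p$ are
 arbitrarily close to $h_0$.
\end{proposition}
\begin{proof}
 This is classical (see \cite{HH}).
 Magnify the coordinates at $p$ by $1/\ell$, and put $z=\ell^2Z$ in
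 Fact~\ref{fact:darboux}.
 The equation for $Z$ is an $O(\ell)$ perturbation of
 $\det D^2Z=\det h_0$, which has a quadratic solution with Hessian $h_0$.
 For small $\ell$, nearby smooth solutions are given by the Dirichlet
 problem on a disc if $K(p)>0$, and by the strictly hyperbolic Cauchy
 problem if $K(p)<0$.
\end{proof}

Near a non-degenerate zero of $K$, local immersions were found by Lin
\cite{L}.
Dong \cite{D} and Cao \cite{C} treated a whole closed curve of zeros under
additional hypotheses.
We need no such hypotheses, since only the shape form has to close up.
As in Han-Khuri \cite{HK}, we treat the elliptic side first and the
hyperbolic side afterwards.
We use the Nash-Moser theorem in the following form.

\begin{fact}[{\cite[II.3.1.1 and III.1.1.1]{H}}]\label{fact:NM}
 Let $\mathcal G$ be a smooth tame map between open subsets of tame
 Fr\'echet spaces.
 If its derivative is everywhere invertible, and the family of inverses is
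 continuous and tame, then $\mathcal G$ is locally invertible.
\end{fact}

\begin{proposition}\label{prop:curve}
 Let $\sigma$ be a closed curve in $\{K=0\}$ along which $dK\ne0$.
 Then there is a shape form $h$ on a neighborhood of $\sigma$ such that
 $h(\sigma',\sigma')\ne0$.
\end{proposition}
\begin{proof}
 Take coordinates $(x,y)\in S^1\times[-\delta,\delta]$ near $\sigma$ with
 $K=y$.
 For a function $\rho$ we set $S=g-\nabla^2\rho$ and
 \[
  \mathcal G(\rho)=
   \frac{S_{xy}^2+y\,(2\rho-|d\rho|^2)\det g}{S_{xx}}-S_{yy},
 \]
 where the subscripts of $S$ denote components.
 This is $\rho_{yy}$ plus terms not containing $\rho_{yy}$.
 By Borel's lemma, there is a function $\rho_0$ with $\rho_0=1$ and
 $\partial_y\rho_0=0$ on $\sigma$ such that $\mathcal G(\rho_0)$ vanishes
 to infinite order on $\sigma$.
 For small $\delta$ and for $\rho$ near $\rho_0$, we have $S_{xx}>0$ and
 $2\rho>|d\rho|^2$.

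 The derivative of $\mathcal G$ at any such $\rho$ has the principal part
 $(\partial_y+b\partial_x)^2+yc\,\partial_x^2$ with $c>0$.
 Replace $x$ by a first integral of $\partial_y+b\partial_x$.
 This change of coordinates obeys tame estimates, and the derivative
 becomes
 \[
   L=\partial_y^2+yc\,\partial_x^2+a_1\partial_x+a_2\partial_y+a_0
   \qquad(c>0).
 \]
 We claim that if $\delta$ is small, then
 \begin{equation}\label{eq:linear}
   Lw=F,\qquad w|_{y=0}=w|_{y=\delta}=0
 \end{equation}
 has a unique smooth solution, with tame estimates.
 Let $\Lambda_k$ be one plus the $C^k$-norm of the coefficients.
 We may assume that $\Lambda_2$ and $1/c$ are bounded independently of
 $\delta$ and $\rho$.
 Write $w_k=\partial_x^kw$ and $F_k=\partial_x^kF$.

 On $\{y\ge0\}$, put $E_k=\|\partial_yw_k\|+\|\sqrt y\,w_{k+1}\|$, with
 $L^2$-norms.
 Since $w_k=0$ on $\sigma$, we have
 \begin{equation}\label{eq:poincare}
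   \|w_k\|\le\delta E_k,\qquad
   \|w_k\|\le\eps E_k+C_\eps E_{k-1}\quad(k\ge1,\ \eps>0).
 \end{equation}
 The first inequality and integration by parts give
 $E_k^2\le C\|w_k\|\,\|Lw_k\|$ for small $\delta$.
 By the Leibniz rule,
 \[
  \|Lw_k\|\le\|F_k\|+C_k\Bigl(E_k+\sum_{j<k}\Lambda_{k-j+1}E_j\Bigr)
  \qquad(k\ge1).
 \]
 The second inequality in \eqref{eq:poincare} lets us absorb $E_k$.
 Hence
 \[
   E_k\le C_k\Bigl(\|F_k\|+\sum_{j<k}\Lambda_{k-j+1}E_j\Bigr)
   \qquad(k\ge0),
 \]
 and induction and interpolation give a tame bound for $E_k$.
 The same bounds hold uniformly for the elliptic operators
 $L+\eps\partial_x^2$, so a solution is obtained as $\eps\to0$.

 On $\{y\le0\}$, we solve the Cauchy problem whose data on $\sigma$ are
 those of the solution just found.
 After subtracting $y\,w_y(x,0)$, we may assume that the data vanish.
 Put $t=-y$ and
 $e_k(t)^2=\int\bigl((\partial_yw_k)^2+tc\,w_{k+1}^2+w_k^2\bigr)dx$.
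 Then
 \[
  e_k'\le\Bigl(\frac1{2t}+\frac{C_k}{\sqrt t}\Bigr)e_k
     +\|F_k(\cdot,t)\|+C_k\sum_{j<k}\Lambda_{k-j+1}e_j.
 \]
 Since $e_k/\sqrt t\to0$ as $t\to0$ and $1/\sqrt t$ is integrable,
 Gronwall's inequality gives uniqueness and tame bounds for $e_k/\sqrt t$.
 A solution is obtained as a limit of the solutions with zero Cauchy data
 at $t=\eps$.

 On both sides, the equation expresses the higher $y$-derivatives through
 those already estimated, again with tame bounds.
 It also shows that the two solutions agree to infinite order on $\sigma$.
 This proves the claim.
 The continuity of the inverse follows from the estimates and the identity
 $L^{-1}-\tilde L^{-1}=L^{-1}(\tilde L-L)\tilde L^{-1}$.

 By Fact~\ref{fact:NM}, every function $C^\infty$-close to
 $\mathcal G(\rho_0)$ is a value of $\mathcal G$.
 Since $\mathcal G(\rho_0)$ is flat on $\sigma$, one of these values
 vanishes near $\sigma$.
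 Now Fact~\ref{fact:darboux} gives $h$.
\end{proof}

\section{A local gluing theorem}\label{sec:glue}

Two given shape forms cannot in general be joined by a single crease,
because \eqref{eq:crease1} and \eqref{eq:crease2} overdetermine the curve.
We join them by inserting small triangles which carry new shape forms.
On a small scale, \eqref{eq:crease2} can be solved by bending the sides
slightly, and \eqref{eq:crease1} becomes a boundary condition for the new
forms.

Let $\sigma$ be a compact regular simple arc on which $K\ne0$.
Let $h_1$, $h_2$ be shape forms on a neighborhood of $\sigma$ with
$h_1(\sigma',\sigma')\ne0$.
Fix a chart in which $\sigma(t)=(t,0)$, and choose one side of $\sigma$.
For a subarc from $\pt A=\sigma(t)$ to $\pt B=\sigma(t+\ell)$, there are
unique affine coordinates $(x,y)$ such that
\begin{itemize}
 \item $\pt A=(0,0)$, $\pt B=(1,1)$, and the chosen side is $\{x>y\}$,
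 \item at $\pt A$, the form $h_1$ is a multiple of $dx^2+dy^2$ if $K>0$,
       and of $dx\,dy$ if $K<0$.
\end{itemize}

\begin{definition}[Model triangles]
 If $K>0$, the {\em model triangle\/} is the equilateral triangle
 $\triangle\pt{ABC}$ on the chosen side.
 If $K<0$, we put $\delta=10^{-3}$ and
 \[
   \pt C=(1-\delta,\ \delta),\qquad \pt O=(1-\delta+\delta^2,\ 1/2).
 \]
 The model triangle is then $\triangle\pt{ABC}$, divided into
 $\Delta_1=\triangle\pt{OAB}$, $\Delta_2=\triangle\pt{OBC}$ and
 $\Delta_3=\triangle\pt{OCA}$.
 All six edges have positive finite slopes.
\end{definition}

\begin{theorem}[The local gluing theorem]\label{thm:glue}
 There is an absolute constant $\eps_0>0$ with the following property.
 Suppose that $\mu:=|h_2(\sigma',\sigma')/h_1(\sigma',\sigma')|$ satisfies
 $|\mu-1|\le\eps_0$ along $\sigma$.
 Let $0<\eta<1$, and let $\ell$ be sufficiently small, uniformly in $t$.
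 Then one can replace the edges of the model triangle by arcs with the same
 end points, and put shape forms on its faces, so that every arc is a crease
 with half angle less than $\eta$.
 Here the form outside $\pt{AB}$ is $h_2$, and the form outside $\pt{BC}$
 and $\pt{CA}$ is $h_1$.

 In the coordinates $(x,y)$, the arcs converge in $C^2$ to the straight
 edges as $\ell\to0$.
 The new forms are continuous on the closed faces.
 The forms and the arcs are $C^\infty$ except at the vertices, and also at
 the vertices if $K<0$.
\end{theorem}

We prepare the proof as follows.
Choose the signs so that $h_j(\sigma',\sigma')>0$.
In the rest of this section, $g$ and all shape forms are divided by
$\ell^2$, while $K$ keeps its meaning.
Then \eqref{eq:GC} is unchanged.
On any fixed disc of the $xy$-plane, $K$ and the coefficients of $g$, $h_1$,
$h_2$ are constant up to $O(\ell)$, in every $C^k$-norm.
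Constants in $O(\ell)$ may depend on $\sigma$, $g$, $h_1$, $h_2$ and $\eta$,
but not on $t$.
We write $\mu$ for its value at $\pt A$.

For an edge $e$ from $\pt P$ to $\pt P+s_eV_e$, we look for an arc
$\gamma_e(s)=\pt P+sV_e+a(s)V_e^\perp$.
The equations \eqref{eq:crease2} and the boundary conditions we impose are
\begin{equation}\label{eq:ode}
  a''=\ell F_1,\quad \phi'=\ell F_2,\qquad
  a(0)=a(s_e)=0,\quad \phi(0)=\eta/2.
\end{equation}
Here $F_1$, $F_2$ are smooth functions of $s$, $a$, $a'$, $\phi$ and of the
values of the two adjacent forms at $\gamma_e(s)$.
They are locally bounded, with all derivatives, uniformly in $\ell$.
In $F_1$ we compute $k$ from one of the two forms.

\begin{lemma}\label{lem:elliptic}
 Theorem~\ref{thm:glue} holds when $K>0$.
\end{lemma}
\begin{proof}
 Let $\Delta$ be the closed equilateral triangle.
 We look for the new form as $h=\nabla^2Z/\sqrt{1-\ell^2|dZ|^2}$, where $Z$
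 vanishes at the three vertices.
 By Fact~\ref{fact:darboux}, we have to solve $\det h=K\det g$, together
 with \eqref{eq:crease1} and \eqref{eq:ode} on the three sides.

 The displacements $aV_e^\perp$ vanish at the vertices.
 So they extend, by a bounded linear operator, to a vector field $\xi$ on
 $\Delta$ of the same H\"older class $C^{2,1/2}$.
 We pull the equations back by $\mathrm{id}+\xi$.
 They become a smooth equation between Banach spaces in the unknowns
 \[
   Z\circ(\mathrm{id}+\xi)\in C^{2,1/2}(\Delta),\qquad
   a\in C^{2,1/2},\qquad \phi\in C^{1,1/2},
 \]
 and this equation depends continuously on $(\ell,t)$.
 For $\ell=0$ it says that $a=0$, $\phi=\eta/2$ and, after $Z$ is divided
 by a constant,
 \begin{equation}\label{eq:model}
  \det D^2Z=1\ \text{ in }\Delta,\qquad
  Z_{ss}=\mu\ \text{ on }\pt{AB},\qquad
  Z_{ss}=1\ \text{ on }\pt{BC},\ \pt{CA},
 \end{equation}
 where $s$ is now the Euclidean arclength.

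 For $\mu=1$, this has a solution with $D^2Z=I$.
 The linearization there is the Dirichlet problem for the Laplacian, with
 right-hand side in $C^{0,1/2}(\Delta)$ and continuous boundary values of
 class $C^{2,1/2}$ on each side.
 This problem is uniquely solvable in $C^{2,1/2}(\Delta)$, because the first
 singular exponent at an angle $\pi/3$ is $3>5/2$
 (\cite[Section 6.4]{G}).
 Hence, for $|\mu-1|$ at most an absolute constant, \eqref{eq:model} has a
 continuous family of solutions with invertible linearization.
 The linearization of the full system at $\ell=0$ is triangular, so it is
 invertible as well.
 The implicit function theorem gives a solution for small $\ell$, uniformly
 in $t$.

 The function $Z$ is smooth in the interior by ellipticity.
 Suppose that $Z$ and $\gamma_e$ are $C^{j,1/2}$ ($j\ge2$) near a point of
 an open side.
 Then $\gamma_e$ is $C^{j+1,1/2}$ by \eqref{eq:ode}.
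 Equation \eqref{eq:crease1} expresses $(Z\circ\gamma_e)''$ through $dZ$,
 $\gamma_e$, $\gamma_e'$ and $\gamma_e''$, so $Z\circ\gamma_e$ is
 $C^{j+1,1/2}$ too.
 By boundary Schauder regularity, so is $Z$.
 Induction completes the proof.
\end{proof}

When $K<0$, the Dirichlet problem on a triangle is not well posed, and this
is the reason for the subdivision.
Each face carries two Riemann invariants, so there are six unknowns for the
six edges.

\begin{lemma}\label{lem:hyperbolic}
 Theorem~\ref{thm:glue} holds when $K<0$.
\end{lemma}
\begin{proof}
 The tensor
 \[
   h=2\sqrt{-K\det g}\ \frac{(dy-p\,dx)(dx-q\,dy)}{1-pq}
 \]
 satisfies the first equation in \eqref{eq:GC}.
 For small $p$ and $q$, the second one is equivalent to
 \begin{equation}\label{eq:riemann}
   p_y+q\,p_x=\ell\,\Phi(x,y,p,q),\qquad
   q_x+p\,q_y=\ell\,\Psi(x,y,p,q),
 \end{equation}
 with $\Phi$, $\Psi$ smooth uniformly in $\ell$.
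 The form $h_1$ has $p,q=O(\ell)$.
 We seek a pair $(p_i,q_i)$ for each face $\Delta_i$.

 {\it Step 1: The boundary conditions.}
 Put
 \[
  (X_1,Y_1)=(1,\,0.9),\qquad (X_2,Y_2)=(\delta,\,0.9),\qquad
  (X_3,Y_3)=(10,\,0.8).
 \]
 We use the six unknowns $P_i=X_i^2p_i$ and $Q_i=Y_i^2q_i$, and denote any
 of them by $w$.
 For a vector $V=(V^x,V^y)$, set $|V|_{P_i}=|V^x|/X_i$ and
 $|V|_{Q_i}=|V^y|/Y_i$.
 To each edge $e$ we assign one unknown $w_e$, and we normalize $V_e$ by
 $|V_e|_{w_e}=1$.
 The last column below gives $|V_e|_w$, rounded to two decimals, for the
 other unknowns $w$ of the faces adjacent to $e$.
 \[
 \begin{array}{c|c|l}
  e & w_e & \text{the other unknowns}\\ \hline
  \pt{OA} & P_1 & Q_1\colon0.56,\quad P_3\colon0.10,\quad Q_3\colon0.63\\
  \pt{AB} & Q_1 & P_1\colon0.90\\
  \pt{OB} & P_2 & Q_2\colon0.56,\quad P_1\colon0.00,\quad Q_1\colon0.56\\
  \pt{BC} & Q_2 & P_2\colon0.90\\
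  \pt{CA} & P_3 & Q_3\colon0.01\\
  \pt{OC} & Q_3 & P_3\colon0.00,\quad P_2\colon0.00,\quad Q_2\colon0.89
 \end{array}
 \]
 Each unknown is assigned to exactly one edge, and in each row
 \begin{equation}\label{eq:dominance}
   \sum_{w\ne w_e}|V_e|_w^2<0.82.
 \end{equation}

 Up to a factor common to both sides of $e$, the part of $h(V,V)$ linear in
 $(p,q)$ is $p\,(V^x)^2+q\,(V^y)^2$.
 Also $a$, $a'$, $a''$ are $O(\ell)$ by \eqref{eq:ode}.
 So \eqref{eq:crease1} can be solved for $w_e$, and takes the form
 \begin{equation}\label{eq:bc}
  w_e=\sum_{w\ne w_e}\pm|V_e|_w^2\,w+R_e\qquad\text{on }\gamma_e.
 \end{equation}
 Here $R_e$ is a smooth function of $s$, $a$, $a'$ and the other unknowns.
 Let $\eps$ be a small absolute constant, to be fixed below.
 Assume that $|\mu-1|\le\eps^2$, and take $\ell$ small depending on $\eps$.
 When the unknowns are at most $\eps$, we then have $|R_e|\le C\eps^2$ and
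 $|\partial R_e/\partial w|\le C\eps$.
 In this proof $C$ denotes absolute constants.

 {\it Step 2: A fixed point problem.}
 Set $\|V\|_w=|V|_w+10^{-4}|V|$.
 Then $\|V_e\|_w<0.92$ for the unknowns in the last column, and
 $\|X_i\partial_x\|_{Q_i}$ and $\|Y_i\partial_y\|_{P_i}$ are less than
 $1/2$.
 For an unknown $w\in C^\infty(\R^2)$, let $[w]_k$ be the supremum of
 $|D^kw(V,\dots,V)|$ over $\R^2$ and over $\|V\|_w\le1$.
 Let $\mathcal K$ be the set of sextuples such that
 \[
   [w]_0\le\eps,\qquad [w]_1\le\eps,\qquad [w]_k\le N_k\quad(k\ge2)
 \]
 for all $w$, where the $N_k$ will be chosen later.
 This is a compact convex subset of $C^\infty(\R^2)^6$.

 Let $\chi$ denote fixed compactly supported cutoff functions, equal to $1$
 near $[0,s_e]$ in $\R$, and near the model triangle in $\R^2$.
 Given an element of $\mathcal K$, we define a new sextuple as follows.
 First solve \eqref{eq:ode} on $\R$, with $F_j$ replaced by $\chi F_j$.
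 For small $\ell$ this is possible by the contraction principle, and
 $\gamma_e'=V_e+O(\ell)$.
 Next let $b_e(s)$ be the right-hand side of \eqref{eq:bc} at $\gamma_e(s)$,
 with $R_e$ replaced by $\chi R_e$.
 Finally, if $w_e=P_i$, define $\tilde P_i=X_i^2\tilde p$ by
 \begin{equation}\label{eq:transport}
   \tilde p_y+\chi q_i\,\tilde p_x=\ell\chi\,\Phi(x,y,\tilde p,q_i),\qquad
   \tilde P_i\circ\gamma_e=b_e.
 \end{equation}
 For small $\eps$, each characteristic of \eqref{eq:transport} crosses
 $\gamma_e$ exactly once, transversally.
 So $\tilde P_i$ is a smooth function on $\R^2$.
 We define $\tilde Q_i$ in the same way, with $x$ and $y$ exchanged.
 The new sextuple depends continuously on the old one.

 {\it Step 3: The set $\mathcal K$ is mapped into itself.}
 We treat $\tilde P=\tilde P_i$; the case of $\tilde Q_i$ is the same.
 By \eqref{eq:dominance}, both $|b_e|$ and $|b_e'|$ are at most
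 $0.82\eps+C\eps^2$.
 Integration along the characteristics gives
 \[
   [\tilde P]_0,\ [\tilde P]_1\le0.82\eps+C\eps^2\le\eps.
 \]
 Let $k\ge2$, and suppose that $N_2,\dots,N_{k-1}$ have been chosen so that
 the corresponding bounds are preserved.
 We write $C_k$ for constants which do not depend on $N_j$ for $j\ge k$.
 By \eqref{eq:ode}, the derivatives of $\gamma_e$ of orders
 $1,\dots,k+1$ are bounded by $C_k$.
 Hence
 \[
    |b_e^{(k)}|\le(0.82+C\eps)\,0.93^kN_k+C_k.
 \]
 Eliminating $y$-derivatives by \eqref{eq:transport}, we have
 \begin{equation}\label{eq:top}
  \bigl|D^k\tilde P(V,\dots,V)-(V^x-\chi q_iV^y)^k\,\partial_x^k\tilde P
  \bigr|\le C_k|V|^k.
 \end{equation}
 With $V=\gamma_e'$, this shows that $W:=X_i^k\partial_x^k\tilde P$
 satisfies $|W|\le(1+C\eps)^k|b_e^{(k)}|+C_k$ on $\gamma_e$.
 Now differentiate \eqref{eq:transport} $k$ times in $x$.
 Since $X_i^k|\partial_x^kQ_i|\le2^{-k}N_k$, we get
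 \[
   |W_y+\chi q_iW_x|\le Ck\eps|W|+C\eps\,2^{-k}N_k+C_k,
 \]
 and the left-hand side vanishes outside the support of $\chi$.
 For small $\eps$ we also have $|V^x-\chi q_iV^y|\le X_i\|V\|_{P_i}$.
 Therefore Gronwall's inequality and \eqref{eq:top} yield
 \[
  [\tilde P]_k\le
   \exp(Ck\eps)\bigl((0.82+C\eps)\,0.93^k+C\eps\,2^{-k}\bigr)N_k+C_k.
 \]
 We fix $\eps$ so that the coefficient of $N_k$ is at most $0.9$ for all
 $k$.
 Then $N_k=10C_k$ has the required property.

 By the Schauder-Tychonoff theorem there is a fixed point in $\mathcal K$.
 It satisfies \eqref{eq:riemann}, \eqref{eq:bc} and \eqref{eq:ode} where
 $\chi=1$, which proves the lemma.
\end{proof}

Lemmas~\ref{lem:elliptic} and \ref{lem:hyperbolic} together prove
Theorem~\ref{thm:glue}.

\section{The proof of Theorem~\ref{thm:A}}\label{sec:A}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
 By Proposition~\ref{prop:curve}, the components of $\{K=0\}$ lie in the
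 interiors of disjoint thin annuli.
 A neighborhood of each annulus carries a shape form $h$ with $h(T,T)\ne0$
 along the boundary of the annulus.
 Let $M'$ be the closure of the complement of these annuli.

 Triangulate $M'$ minus a collar of its boundary, cut each triangle into
 three quadrilaterals, and join the boundary vertices across the collar to
 $\partial M'$.
 This divides $M'$ into quadrilaterals.
 After adjusting the edges near the vertices, we may assume that all angles
 at any one vertex have the same value $\theta<\pi$.
 At a vertex on $\partial M'$ there are two right angles.

 On each edge we choose a positive continuous function $k$, such that
 $k=|h(T,T)|$ on $\partial M'$, and such that the two values at each corner
 satisfy
 \begin{equation}\label{eq:corner}
   k_1k_2=|K|\sin^2\theta.
 \end{equation}
 At an interior vertex we take all values equal to $\sqrt{|K|}\sin\theta$.
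 At a boundary vertex, \eqref{eq:corner} determines the value on the single
 interior edge.

 Identify a quadrilateral with the unit square by a diffeomorphism.
 On it we consider the tensor
 \[
    h_0=a\,dx^2+\frac{K\det g}{a}\,dy^2\qquad(a>0),
 \]
 which satisfies $\det h_0=K\det g$.
 The requirement $|h_0(T,T)|=k$ determines $a$ on each side.
 These values agree at the corners by \eqref{eq:corner}, and we extend them
 to a positive continuous function on the square.

 By Proposition~\ref{prop:point} and compactness, the square is covered by
 finitely many open sets which carry shape forms as close to $h_0$ as we
 wish.
 Divide the square by a coordinate grid so fine that each closed cell lies
 in one of these sets, and give the cell the corresponding form.
 We regard the annuli as cells too.
 Thus $M^2$ is divided into cells by a graph $\Gamma_0$, and each cell has a
 shape form defined on a neighborhood of its closure.
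 If the approximation is close enough, the following hold.
 \begin{enumerate}
  \item Along each edge of $\Gamma_0$, the two adjacent forms satisfy the
        hypothesis of Theorem~\ref{thm:glue}, in either order.
  \item Where $K>0$, each angle of a cell at a vertex of $\Gamma_0$ exceeds
        $80^\circ$, when measured by the form of that cell.
        Where $K<0$, the form takes both signs in each such angle.
 \end{enumerate}
 The graph $\Gamma_0$ does not depend on $\eta$.

 Divide each edge of $\Gamma_0$ into a large even number of subarcs of equal
 parameter length $\ell$, and apply Theorem~\ref{thm:glue} to each subarc.
 We put the triangles on each half of the edge on the left-hand side, as
 seen from the nearer end of the edge.
 The form $h_1$ is that of the cell on the chosen side, and $h_2$ is that of
 the other cell.

 For small $\ell$, these triangles meet only at common end points of their
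 bases.
 Along one edge this holds because the base angles of the model triangles
 are acute.
 Near a vertex of $\Gamma_0$, each angle of a cell contains only one row of
 triangles.
 By (2), this row stays at a positive angle from the other side of that
 angle.
 Indeed, a base angle is $60^\circ$ if $K>0$, and it contains no null
 direction of $h_1$ if $K<0$.

 The rows of triangles replace the edges of $\Gamma_0$.
 Each component of their complement lies in a small neighborhood of one
 cell, and we give it the form of that cell.
 By Theorem~\ref{thm:glue}, this is a creased structure with half angles
 less than $\eta$.
 Each triangle contributes at most three edges at a vertex.
 So we may take for $m$ three times the largest valence of $\Gamma_0$.
\end{proof}

\section{The proof of Theorem~\ref{thm:B}}\label{sec:B}

We shall fold the creased structure by reflections in planes.
We use two known results.

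\begin{fact}[\cite{Na,Ku}]\label{fact:NK}
 An embedding of a closed Riemannian surface into $\R^3$ which strictly
 shortens all tangent vectors is a uniform limit of isometric embeddings of
 class $C^1$.
\end{fact}

\begin{fact}[\cite{CM}]\label{fact:CM}
 A closed oriented Riemannian surface has arbitrarily fine geodesic
 triangulations with all angles in $[50^\circ,75^\circ]$.
\end{fact}

\begin{lemma}\label{lem:affine}
 Consider a creased structure as in Theorem~\ref{thm:A}.
 Let $U$ be a convex open set of sufficiently small diameter which contains
 no vertex.
 Then, in normal coordinates, the differential of a developing map on $U$
 differs from a constant linear isometry by at most $Cm\eta$, where $C$ is
 an absolute constant.
\end{lemma}
\begin{proof}
 Each point of $M^2$ is the center of a disc which $\Gamma$ divides into at
 most $m$ sectors.
 We take it so small that the differential of a realization varies by less
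 than $\eta$ on each sector.
 A small set $U$ lies in one of these discs.
 If the center is a vertex, we lift $U$ to the universal cover of the
 punctured disc.
 There it meets at most $2m+1$ consecutive sectors, by convexity.
 In every case the differential jumps by at most $2\eta$ between neighboring
 sectors, by Lemma~\ref{lem:crease}.
\end{proof}

The flat model of the folding is a variant of the one in \cite{Z,BZ}.
We need it with both an even and an odd number of pleats.
Take a planar triangulation with angles in $[45^\circ,80^\circ]$.
The {\em kite\/} of an edge $\pt A_1\pt A_2$ is the quadrilateral
$\pt A_1\pt B_-\pt A_2\pt B_+$, where $\pt B_\pm$ are the circumcenters of
the two adjacent triangles.
The kites tile the triangulated region.
In suitable Euclidean coordinates $(x,t)$,
\[
  \pt A_1=(-d,0),\quad \pt A_2=(d,0),\quad \pt B_\pm=(0,t_\pm),\qquad
  \cot80^\circ\le\pm t_\pm/d\le1.
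\]
The circumradii are $R_\pm=(d^2+t_\pm^2)^{1/2}$.

\begin{lemma}\label{lem:flat}
 Let $n\in\{2,3\}$, let $\beta>0$ be small, and put
 $\alpha=\sqrt{1-\beta^2}$.
 There are points $\pt Z_j=(0,z_j)$, with
 $t_-=z_0<z_1<\dots<z_{n+1}=t_+$, and a map $F$ of the kite into
 $\R^2\times\R$ which is affine and isometric on each
 $\triangle\pt A_i\pt Z_j\pt Z_{j+1}$, such that
 \[
    F(\pt A_i)=(\alpha\pt A_i,0),\qquad
    F(\pt B_\pm)=(\alpha\pt B_\pm,\beta R_\pm).
 \]
 Moreover, there are absolute constants $c,C>0$ with the following
 properties.
 \begin{enumerate}
  \item All angles of these triangles are at least $c$, and $dF$ differs from
        the inclusion $\R^2\to\R^3$ by at most $C\beta$.
  \item The differential $dF$ jumps by at least $c\beta$ across every edge,
        including the edges between two kites.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Identify the plane $\{x=0\}$ in $\R^3$ with the complex plane, so that the
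 height is the imaginary part.
 Put $\vartheta(t)=\arg(t+i\beta d)\in(0,\pi)$.
 Let $\Theta$ be the continuous function which equals $\vartheta$ on
 $[z_1,z_2]$ and satisfies $\Theta'=\pm\vartheta'$, with a change of sign at
 each of $z_1,\dots,z_n$.
 We set
 \[
    F(0,t)=|t+i\beta d|\,e^{i\Theta(t)}.
 \]
 On each $[z_j,z_{j+1}]$ this is a straight segment of unit speed.
 Its distance from $F(\pt A_i)$ is $(d^2+t^2)^{1/2}$.
 So the affine extension of $F$ to each triangle is isometric.

 The prescribed points $b_\pm=\alpha t_\pm+i\beta R_\pm$ have the correct
 modulus.
 The conditions $\Theta(t_\pm)=\arg b_\pm$ read
 $2\vartheta(z_1)=\arg b_-+\vartheta(t_-)$ and
 \[
  2\vartheta(z_2)=
  \begin{cases}
    \arg b_++\vartheta(t_+) & (n=2),\\
    \arg b_+-\vartheta(t_+)+2\vartheta(z_3) & (n=3).
  \end{cases}
 \]
 When $n=3$ we take $z_3=t_+/2$.
 These equations determine $z_1$ and $z_2$, and as $\beta\to0$,
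 \[
  z_1\to\frac{2d\,t_-}{R_-+d},\qquad
  z_2\to\frac{2d\,t_+}{R_++d}\ \ (n=2),\qquad
  z_2\to\frac{2d\,t_+}{R_++3d}\ \ (n=3).
 \]
 Since $R_\pm\ge d/\sin80^\circ$, the $z_j$ are correctly ordered and
 uniformly separated.
 This gives (1).

 The height of $F$, divided by $\beta$, converges to a piecewise affine
 function $\omega$ which is even in $x$.
 On $\triangle\pt A_1\pt Z_j\pt Z_{j+1}$ we have $\omega_x=(-1)^{j+1}$.
 So $d\omega$ jumps by at least $2$ across each edge inside the kite.
 Along $\pt A_1\pt B_\pm$ the derivative of $\omega$ is $1$.
 Hence its outer normal derivative there is $-\tan(\psi/2)$ or
 $\cot(\psi/2)$, where
 $\psi=\angle\pt A_2\pt A_1\pt B_\pm\in[10^\circ,45^\circ]$.
 The jump between two kites is a sum of two such numbers, which is bounded
 away from $0$.
 This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
 Let $f_0$ be a short embedding.
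 Fix a small $\beta>0$, and let $\alpha$ be as above.
 Applying Fact~\ref{fact:NK} to $\alpha^2f_0$ and the metric $\alpha^2g$, we
 get a $C^1$-embedding $u$ close to $f_0$ with $du\cdot du=\alpha^2g$.
 We fix a unit normal field of $u$.
 It suffices to approximate $u$.

 Take a creased structure as in Theorem~\ref{thm:A}, with $\eta$ small
 depending on $\beta$ and $m$.
 Then take a very fine triangulation $\mathcal T$ as in Fact~\ref{fact:CM}.
 We may assume that every vertex of $\Gamma$ is a vertex of $\mathcal T$,
 and that the angles lie in $[45^\circ,80^\circ]$.
 Indeed, nearby vertices of $\mathcal T$ can be moved onto those of $\Gamma$
 by a diffeomorphism which tends to the identity in $C^1$ as the mesh tends
 to $0$.

 Magnify a neighborhood of an edge of $\mathcal T$ to unit size.
 As the mesh tends to $0$, the metric becomes Euclidean and $u$ becomes a
 similarity with ratio $\alpha$.
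 So we can compare with the model of Lemma~\ref{lem:flat}.
 Below, ``close'' means that the error after this magnification is as small
 as we wish, provided that $\eta$ and then the mesh are small enough.
 This is uniform over $M^2$, since for fixed $\beta$ the models form a
 compact family.
 In each triangle of $\mathcal T$ we choose a point $\pt B$ close to the
 model circumcenter.
 This divides $M^2$ into kites.

 {\it Step 1: The number of pleats.}
 We say that two developing maps have the same or opposite
 {\em handedness\/} according as the congruence between them preserves or
 reverses the orientation.
 We shall divide each kite into $2n+2$ small triangles as in
 Lemma~\ref{lem:flat}.
 We want to assign a handedness to each small triangle, so that adjacent
 ones get opposite values.

 Six small triangles meet at each point $\pt B$, which is not a vertex of
 $\Gamma$.
 We give them alternating values.
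 The interior of a kite is simply connected and contains no vertex of
 $\Gamma$.
 Its small triangles form a row of $n+1$ pairs, and the first and last pairs
 already have their values.
 The alternation extends over the row for exactly one $n\in\{2,3\}$, and we
 choose this $n$.

 {\it Step 2: A polyhedron.}
 Let $\pt{PQ}$ be a short geodesic segment with no vertex of $\Gamma$ in its
 interior.
 Its {\em chord\/} is the distance between the images of $\pt P$ and $\pt Q$
 under a developing map along the open segment.
 For the segments used below, the chord is close to the length, by
 Lemma~\ref{lem:affine}.
 We claim that the points $\pt Z_j$ can be chosen, and all vertices can be
 mapped into $\R^3$, close to the model, so that the end points of every
 edge are mapped to points whose distance equals its chord.

 Map each vertex $\pt A$ of $\mathcal T$ to $u(\pt A)$.
 The image of a point $\pt B$ is then determined by its three chords to the
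 vertices of its triangle, because the three spheres meet transversally in
 the model.
 We take the solution on the side of the unit normal.

 In each kite, fix $\pt Z_2,\dots,\pt Z_n$ close to their model positions,
 and let $\pt Z_1=(0,z)$ vary with $z$ near $z_1$.
 The chords to $\pt A_1$ and $\pt A_2$ confine the image of each $\pt Z_j$
 to a circle around the line through $u(\pt A_1)$ and $u(\pt A_2)$.
 In the model, the angle between consecutive points around this line lies in
 $(0,\pi)$.
 So the chord $\pt Z_j\pt Z_{j+1}$ determines this angle continuously, and we
 give it the same sign as in the model.
 Starting from $\pt B_+$, we thus place $\pt Z_n,\dots,\pt Z_1$ in turn.
 Starting from $\pt B_-$, we get a second position for $\pt Z_1$ on the same
 circle.
 The difference of the two angular positions is continuous in $z$ and close
 to $2\vartheta(z)-2\vartheta(z_1)$.
 Since $\vartheta$ is strictly monotone, the difference vanishes for some
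 $z$ close to $z_1$.
 This proves the claim.

 {\it Step 3: Folding.}
 Around each edge $e$ of a small triangle, take a thin open rhombus $R_e$
 with diagonal $e$.
 Its acute angle is a small absolute constant.
 We choose it so that the rhombi are disjoint, and so that the union of the
 interior of a small triangle $\Delta$ with its three rhombi is convex.
 This union contains no vertex of $\Gamma$.
 By Step 2, exactly two developing maps on it send the vertices of $\Delta$
 to their assigned images, and they differ by a reflection.
 Let $f_\Delta$ be the one with the handedness chosen in Step 1.
 By Lemma~\ref{lem:affine}, $df_\Delta$ is everywhere close to the
 differential of the model map on $\Delta$.

 Suppose that $\Delta$ and $\Delta'$ share the edge $e$.
 On $R_e$ we have $f_{\Delta'}=S\circ f_\Delta$, where the congruence $S$
 reverses the orientation and fixes the images of both ends of $e$.
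 So $S$ is the reflection in a plane $\Pi$.
 Let $H$ be the signed distance from $\Pi$, composed with $f_\Delta$.
 Then $H$ vanishes at both ends of $e$, and its derivative in the direction
 of $e$ is close to $0$.
 By Lemma~\ref{lem:flat}~(2), its derivative in the perpendicular direction
 has a constant sign and absolute value at least $c\beta/4$.
 Hence $\{H=0\}$ is a Lipschitz graph over $e$ with small slope, which joins
 the ends of $e$ inside $R_e$.
 On this arc $f_\Delta=f_{\Delta'}$.

 Replace every edge $e$ by this arc, and put $f=f_\Delta$ on the curved
 triangle corresponding to $\Delta$.
 Then $f\colon M^2\to\R^3$ is continuous.

 {\it Step 4: The pieces are finite in number.}
 Restrict $H$ to an edge of $\Gamma$.
 By Lemma~\ref{lem:crease}, the image of this edge is a $C^2$-curve with
 non-zero curvature, up to its end points.
 Its osculating plane is close to the plane of the model face, so it is not
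 parallel to $\Pi$.
 Thus $H'$ and $H''$ never vanish together, and the zeros of $H$ on the edge
 cannot accumulate.
 So each new arc meets $\Gamma$ in finitely many points.
 Between them it is a regular level curve of $H$ in a face of $\Gamma$.
 The new arcs and $\Gamma$ therefore form a graph, and $f$ is piecewise
 smooth isometric.
 By Theorem~\ref{thm:glue}, a piece can fail to be $C^\infty$ up to its
 boundary only at a vertex of $\Gamma$ where $K>0$.

 {\it Step 5: The map $f$ is an embedding.}
 By Lemma~\ref{lem:flat}~(1), we have $|df-du|\le1/4$ on every face if
 $\beta$ is small.
 So $f-u$ is Lipschitz with constant $1/4$.
 Since $u$ is $C^1$, there is $r>0$, independent of $\mathcal T$, such that
 $|u(p)-u(q)|\ge\frac12\operatorname{dist}(p,q)$ whenever
 $\operatorname{dist}(p,q)\le r$.
 Hence $f$ separates distinct points at distance at most $r$.
 For pairs at distance at least $r$, the number $|u(p)-u(q)|$ has a positive
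 lower bound.
 Finally, $f=u$ at the vertices of $\mathcal T$, so $f$ tends to $u$
 uniformly as the mesh tends to $0$.
 Thus $f$ is injective for a sufficiently fine $\mathcal T$, and it
 approximates $u$.
\end{proof}

\end{document}
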